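# Blenders near whiskered tori and generic transitivity in a priori unstable Hamiltonian systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** An a priori unstable system is a small perturbation $H_0+\varepsilon H_1$ of the product of a pendulum and $n$ rotators. Its energy level contains a normally-hyperbolic manifold, which is foliated by whiskered tori at $\varepsilon=0$. We prove that, for any $n\ge2$, for an open and dense set of real-analytic $H_1$ and all sufficiently small $\varepsilon\neq0$, this entire manifold lies in the closure of one orbit. As a consequence, Arnold diffusion between arbitrarily prescribed actions is generic in the analytic class, for any number of degrees of freedom and without convexity. For convex time-periodic systems we obtain drift of arbitrarily large size.

## 1. Introduction

In this paper, we study the instability of a priori unstable Hamiltonian systems with arbitrarily many degrees of freedom. We show that a generic analytic perturbation makes the dynamics near the unperturbed whiskered tori topologically transitive, at every scale and across every resonance. The small scales are handled by a blender, which we build by the mechanism that Li and Turaev [LT] found near whiskered tori of symplectic maps.

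### 1.1. Transitivity of the normally-hyperbolic manifold

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $n\ge 2$. Consider
$$H_\varepsilon(I,\varphi,p,q)=h(I)+\tfrac12p^2+V(q)+\varepsilon H_1(I,\varphi,p,q),$$
where $(I,\varphi)\in\mathbb R^n\times\mathbb T^n$ and $(p,q)\in\mathbb R\times\mathbb T$. The functions $h$ and $V$ are $C^\infty$. The potential $V$ attains its global maximum only at $q=0$, this maximum is non-degenerate, and $V(0)=0$. Let $\gamma(t)=(p_0(t),q_0(t))$ be the homoclinic orbit of the pendulum with $p_0>0$ and $q_0(0)=\pi$.

Put $\omega=\nabla h$. Let $\Sigma$ be a compact connected component of a regular level $\{h=E\}$. Our only assumption on it is:

**(H)** The Gauss map $I\mapsto\omega(I)/|\omega(I)|$ of $\Sigma$ has at most countable fibers.

Every strictly convex $\Sigma$ satisfies (H), but convexity is not required.

Each set $\{I\}\times\mathbb T^n\times\{p=q=0\}$, $I\in\Sigma$, is a whiskered torus of $H_0$. Their union $\Lambda_0$ is a compact normally-hyperbolic manifold in $\{H_0=E\}$. For small $\varepsilon$ it has a continuation $\Lambda_\varepsilon\subset\{H_\varepsilon=E\}$.

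Fix a bounded open neighborhood $\mathcal V$ of the closure of $\Sigma\times\mathbb T^n\times\gamma(\mathbb R)$. We call a Banach space $\mathcal B$ of smooth real functions *admissible* if

- its norm dominates the $C^r(\mathcal V)$ norm for every $r$, and
- it contains all trigonometric polynomials in $(\varphi,q)$.

The main example is the space of real-analytic functions with a bounded holomorphic extension to a given bounded complex neighborhood of $\overline{\mathcal V}$. Its subspace of potentials $H_1(\varphi,q)$ is admissible too.

**Theorem A.** *Let $\mathcal B$ be admissible. There is an open and dense set $\mathcal U\subset\mathcal B$ such that, for every $H_1\in\mathcal U$ and all sufficiently small $\varepsilon\ne0$, the following holds. Every open subset of $\{H_\varepsilon=E\}$ that meets $\Lambda_\varepsilon$ contains a point whose forward orbit stays in $\mathcal V$ and accumulates at every point of $\Lambda_\varepsilon$. The bound on $\varepsilon$ is locally uniform in $H_1$.*

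The orbit therefore approaches each surviving whiskered torus, and also each elliptic island of the flow on $\Lambda_\varepsilon$, however small. Since $\Lambda_\varepsilon$ is $O(\varepsilon)$-close to $\Lambda_0$, we immediately obtain

**Corollary B.** *For $H_1\in\mathcal U$ there is $c>0$ such that, for every small $\varepsilon\neq0$, one orbit of $H_\varepsilon$ has the following property. For any sequence $I_1,I_2,\ldots\in\Sigma$ there are times $t_1<t_2<\cdots$ with $|I(t_i)-I_i|<c|\varepsilon|$.*

In the time-periodic case the normally-hyperbolic manifold is not compact, and we prove a statement on the size of the drift.

**Corollary C.** *Let $m\ge1$, and let $h:\mathbb R^m\to\mathbb R$ have positive definite Hessian. Let $\mathcal B$ be a Banach space of functions $H_1(I,\varphi,p,q,t)$, $2\pi$-periodic in $t$. Assume that its norm dominates all $C^r$ norms on compact sets and that it contains the trigonometric polynomials in $(\varphi,q,t)$. For a residual set of $H_1\in\mathcal B$, for every $R$ and all sufficiently small $\varepsilon\ne0$, some orbit goes from $\{|I|<1\}$ to $\{|I|>R\}$.*

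### 1.2. Earlier results

Arnold [A] gave an example of drift in the actions and conjectured that such drift is typical. For a priori unstable systems, large drift was established in smooth classes by Cheng and Yan [CY1, CY2] and Bernard [B], under convexity, and by Treschev [T1] for one rotator. For several rotators, Treschev [T2] treated the region away from low-order resonances. Delshams, de la Llave and Seara [DLS2] crossed resonances for perturbations that are trigonometric polynomials in the angles.

Less is known in the analytic class, where perturbations cannot be localized. Using the mechanism of Gidea, de la Llave and Seara [GLS], Chen and de la Llave [CL] proved that a drift independent of $\varepsilon$ is generic. Its size depends on $H_1$ and may be small. Delshams and Zhang [DZ] obtained drift of any prescribed size for one rotator with periodic forcing. To our knowledge, the analytic genericity of global drift for an arbitrary number of rotators has remained open. Corollaries B and C establish it.

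The transitivity in Theorem A goes beyond drift. Transitive sets that spread over the whole center were constructed by Nassiri and Pujals [NP] for specially designed smooth perturbations. Theorem A gives such a set for generic analytic $H_1$ and every small $\varepsilon$.

**Remark 1.1.** We do not estimate the diffusion time. We also do not treat several pendula or a priori stable systems.

### 1.3. The blender mechanism

The key observation of [LT] concerns orbits that return along a homoclinic excursion after passages of different length near a whiskered torus. After rescaling, the return maps are close to affine maps with a common hyperbolic linear part. Since the rotation on the torus is irrational, their translation parts fill a fine grid. This gives the covering property of a blender [BD].

In [LT] the torus is one-dimensional, and the hyperbolicity comes from a homoclinic tangency. Here the dimension is arbitrary, and no further perturbation is allowed. We get hyperbolicity by combining the twist with a number of iterates of the scattering map of order $1/\varepsilon$. Compositions of a twist map with a near-identity map were used to build blenders by Guardia and Paradela [GP] and Paradela [P]. Our covering argument takes place on $\Lambda_\varepsilon$ itself. It shows that any open set which reaches a certain box of fixed size spreads over the whole box.

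It remains to bring every open set to this box. Following [GLS] and [GT], we use Poincaré recurrence on $\Lambda_\varepsilon$ in place of any information on its invariant tori. We then argue as in geometric control theory [K]. On completely resonant tori all available homoclinic intersections may be degenerate, so we work with topological crossings throughout.

### 1.4. Organization of the paper

In Section 2 we introduce the scattering map and the genericity conditions, state the main intermediate results, and derive Theorem A and Corollary C from them. Section 3 relates orbits of $H_\varepsilon$ to sets invariant under the scattering map. In Section 4 we show that such sets become dense as $\varepsilon\to0$. The blender is constructed in Section 5. The Appendix contains the first-order computation and the proof of genericity.

## 2. Definitions and detailed setting

We call $I\in\Sigma$ *non-resonant* if $\langle k,\omega(I)\rangle\neq0$ for all $k\in\mathbb Z^n\setminus\{0\}$, and *periodic* if $\omega(I)$ is proportional to an integer vector.

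By (H), the periodic actions form an at most countable set. The non-resonant actions are dense. Indeed, if $\langle k,\omega\rangle$ vanished on an open subset of $\Sigma$, the Gauss map would have rank less than $n-1$ there, and hence an uncountable fiber. So the claim follows from Baire's theorem.

From now on $\varepsilon>0$; the other sign is obtained by replacing $H_1$ with $-H_1$. We denote by $\Phi^t$ the flow in $\mathcal V\cap\{H_\varepsilon=E\}$. All orbit segments are understood to stay in $\mathcal V$.

### 2.1. Inner flow and scattering map

Put $N=\Sigma\times\mathbb T^n$, and write $z=(I,\varphi)$ for its points. The unperturbed inner flow is $\phi^t(I,\varphi)=(I,\varphi+t\omega(I))$. Its derivative grows only polynomially in $t$. The theory of normal hyperbolicity [F, HPS] therefore gives the following, for any fixed order of smoothness and all small $\varepsilon$.

- The manifold $\Lambda_\varepsilon$ is the image of an embedding of $N$, which is the inclusion at $\varepsilon=0$. We use it to identify $\Lambda_\varepsilon$ with $N$, and denote the flow on it by $\phi^t_\varepsilon$.
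- Each $z\in N$ has one-dimensional strong-stable and strong-unstable leaves $W^{ss}(z)$ and $W^{uu}(z)$. The flow takes them to the leaves of $\phi_\varepsilon^t z$. They foliate $W^s(\Lambda_\varepsilon)$ and $W^u(\Lambda_\varepsilon)$.
- The embedding and compact parts of the leaves are smooth in $(z,\varepsilon)$, with bounds uniform for $H_1$ in bounded subsets of $\mathcal B$.

The restriction of the symplectic form $\Omega$ to $\Lambda_\varepsilon$ has rank $2n-2$, and its kernel is the flow direction. The volume form whose contraction with the vector field equals $\Omega^{n-1}$ is invariant. Hence *recurrent points of $\phi^t_\varepsilon$ are dense in $N$*.

Let $\Pi$ be the cross-section $\{q=\pi\}$ in the energy level, near $N\times\{\gamma(0)\}$. We use $(I,\varphi)$ as coordinates on $\Pi$. Let $x^u(z)$ and $x^s(z)$ be the first intersections with $\Pi$ of the branches of $W^{uu}(z)$ and $W^{ss}(z)$ that follow $\gamma$. Let $\mathrm{pr}$ be the nearest-point projection onto $N$. Define
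$$\sigma_\varepsilon=(\mathrm{pr}\circ x^s)^{-1}\circ\mathrm{pr}\circ x^u,\qquad \Delta_\varepsilon=\varepsilon^{-1}\,(h\circ x^s\circ\sigma_\varepsilon-h\circ x^u).$$
Then $\sigma_\varepsilon$ is a diffeomorphism of $N$. The sign of $\Delta_\varepsilon(z)$ tells on which side of the hypersurface $x^s(N)\subset\Pi$ the point $x^u(z)$ lies. Moreover,
$$x^u(z)=x^s(w)\iff \Delta_\varepsilon(z)=0\ \text{ and }\ w=\sigma_\varepsilon(z).$$
Thus, on the zero set of $\Delta_\varepsilon$, the map $\sigma_\varepsilon$ is the scattering map of [DLS1].

The Melnikov potential is
$$M(I,\varphi)=\int_{\mathbb R}\big[H_1(I,\varphi+t\omega(I),\gamma(t))-H_1(I,\varphi+t\omega(I),0,0)\big]\,dt .$$
We write $\partial_\omega=\langle\omega(I),\partial_\varphi\rangle$. Let $X$ be the orthogonal projection of $(-\partial_\varphi M,\partial_IM)$ to $TN$, and let $\xi$ be the action component of $X$. Note that $\xi=-\partial_\varphi M$ wherever $\partial_\omega M=0$.

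**Lemma 2.1.** *In $C^{2n+1}(N)$, uniformly for bounded $H_1$,*
$$\Delta_\varepsilon=\partial_\omega M+O(\varepsilon),\qquad\sigma_\varepsilon=\mathrm{id}+\varepsilon X+O(\varepsilon^2).$$

This standard computation is recalled in Section A1.

### 2.2. Genericity conditions

At a point of $\Sigma$ farthest from the origin, the second fundamental form is definite. Close to that point we fix a non-resonant action $I^*$ where this form is still non-degenerate. We call a zero of $\partial_\omega M$ *simple* if $\partial^2_\omega M\neq0$ there.

**(C1)** The functions $\partial_\omega M,\dots,\partial_\omega^{2n}M$ have no common zero in $N$.

**(C2)** On every non-periodic orbit of $\phi^t$, the vectors $\partial_\varphi M$ at the simple zeros of $\partial_\omega M$ span $\omega(I)^\perp$.

**(C3)** If $I$ is periodic, no orbit of $\phi^t$ contains two distinct critical points of $M(I,\cdot)$.

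**(C4)** For every $I\in\Sigma$, at most $n$ critical points of $M(I,\cdot)$ have the same critical value.

**(C5)** The function $M(I^*,\cdot)$ is Morse.

These conditions are invariant under $H_1\mapsto-H_1$.

**Lemma 2.2.** *Conditions (C1)–(C5) hold for a residual set of $H_1\in\mathcal B$.*

The proof is in Section A2. We now fix $H_1$ satisfying (C1)–(C5). By an *approximating sequence* we mean a sequence of systems $H_0+\varepsilon_jH_1^j$ with $\varepsilon_j\to0^+$ and $H_1^j\to H_1$ in $\mathcal B$. We give their objects the index $j$.

By (C1) and Lemma 2.1, for large $j$,
$$\text{the zeros of }\Delta_j\text{ and of }\Delta_j\circ\sigma_j^{-1}\text{ are isolated on every orbit of }\phi_j^t. \tag{2.1}$$

### 2.3. Forward sets: proof of Theorem A

We omit the index $\varepsilon$ on $\sigma$ and $\Delta$ when one system is considered.

**Definition 2.3.** A non-empty set $C\subset N$ is a *forward set* if it is $\phi_\varepsilon^t$-invariant, equals the closure of its interior, and satisfies:

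**(T)** If $z\in C$, $t_1<t_2$ and $\Delta(\phi_\varepsilon^{t_1}z)\,\Delta(\phi_\varepsilon^{t_2}z)<0$, then there is $t\in(t_1,t_2)$ with $\Delta(\phi_\varepsilon^tz)=0$ and $\sigma(\phi_\varepsilon^tz)\in C$.

A *backward set* is defined in the same way, with $\sigma^{-1}$ and $\Delta\circ\sigma^{-1}$ in place of $\sigma$ and $\Delta$.

Since $C$ is closed, it suffices to check (T) for $z$ in a dense subset of $C$.

For an open subset $W$ of the energy level, put
$$W^+=\bigcup_{t\ge0}\Phi^t(W),\qquad A(W)=\{z\in N: W^{ss}(z)\cap W^+\neq\emptyset\}.$$

**Lemma 2.4.** *If $W$ meets $W^s(\Lambda_\varepsilon)$, then $A(W)$ is open and its closure is a forward set.*

**Lemma 2.5.** *Assume (2.1). If $C\ne N$ is a forward set, then $\overline{N\setminus C}$ is a backward set.*

**Proposition 2.6.** *Along an approximating sequence, any sequence of forward sets converges to $N$ in the Hausdorff metric. The same holds for backward sets.*

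**Proposition 2.7.** *There is a non-empty open set $U\subset N$ such that, along any approximating sequence and for all large $j$, every forward set that meets $U$ contains $U$.*

The lemmas are proved in Section 3, and the propositions in Sections 4 and 5. Together they give

**Theorem D.** *Let $H_1$ satisfy (C1)–(C5). For all perturbations close to $H_1$ in $\mathcal B$ and all sufficiently small $\varepsilon>0$, the only forward set is $N$.*

*Proof.* Otherwise there is an approximating sequence with forward sets $C_j\neq N$. By Lemma 2.5 and Proposition 2.6, both $C_j$ and $\overline{N\setminus C_j}$ meet $U$ for large $j$. By Proposition 2.7, $U\subset C_j$. As $U$ is open, it cannot then meet $\overline{N\setminus C_j}$, a contradiction. $\square$

*Proof of Theorem A.* For each $H_1$ satisfying (C1)–(C5), take an open neighborhood on which Theorem D applies for both signs of $\varepsilon$. Let $\mathcal U$ be the union of these neighborhoods. It is open, and it is dense by Lemma 2.2.

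Let $W$ be an open set meeting $W^s(\Lambda_\varepsilon)$, and let $O$ be an open set meeting $\Lambda_\varepsilon$. By Lemma 2.4 and Theorem D, $A(W)$ is open and dense, so it contains a recurrent point of $O$. Hence some point of $W\cap W^s(\Lambda_\varepsilon)$ visits $O$ at arbitrarily large times.

Take a countable base of the topology, and list its members that meet $\Lambda_\varepsilon$ as $O_1,O_2,\ldots$, each infinitely often. Starting from the given open set $W_0$, the previous paragraph yields open sets $W_i$ meeting $W^s(\Lambda_\varepsilon)$ and times $t_i>i$ such that
$$\overline{W_i}\subset W_{i-1}\ \text{ is compact},\qquad\Phi^{t_i}(W_i)\subset O_i .$$
Any point of $\bigcap_i\overline{W_i}$ has the required orbit. $\square$

*Proof of Corollary C.* Fix an integer $R\geq1$. Treat $t$ as an angle with conjugate action $a$, so that $h$ is replaced by $a+h(I)$. Let $\tilde h$ be a smooth convex regularized maximum of $a+h(I)$ and $a^2+|I|^2-\rho^2$. Its zero level $\Sigma$ is compact and strictly convex. For large $\rho$, we have $\tilde h=a+h(I)$ near the part $\{a=-h(I),\ |I|\le R+2\}$ of $\Sigma$.

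Apply Theorem A to $\tilde h$, with a thin neighborhood $\mathcal V$. We get an orbit that starts near $(a,I)=(-h(0),0)$ and later reaches $|I|=R+1$. Up to the first such moment it is an orbit of the original system. It remains to intersect the open and dense sets over all $R$. $\square$

## 3. Orbits near the normally-hyperbolic manifold

### 3.1. Proof of Lemma 2.4

The set $A=A(W)$ is non-empty and forward invariant. It is open because the leaves depend continuously on $z$. Put $C=\overline A$. If $z\in A$ is recurrent, then $\phi_\varepsilon^{-t}z$ is a limit of forward iterates of $z$. Hence $C$ is invariant.

We use the inclination lemma (see e.g. [S]) in the following form. Let $\beta$ be an arc transverse to $W^s(\Lambda_\varepsilon)$ at a point of $W^{ss}(z)$, and let $\phi^{T_i}_\varepsilon z\to z$ with $T_i\to\infty$. Then every compact arc of $W^{uu}(z)$ is a uniform limit of arcs contained in $\Phi^{T_i}(\beta)$.

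Let us recall why. By the cone argument, the images of $\beta$ contain arcs of fixed size tangent to a strong-unstable cone, and these arcs contract backwards at the fast rate. Any limit of them is thus backward asymptotic to the orbit of $z$ at that rate, so it is a local piece of $W^{uu}(z)$. Longer pieces are obtained by iteration.

We now check (T). By invariance we may assume $t_1\ge1$, and by density we may assume that $z\in A$ is recurrent. The open set $W^+$ contains an arc $\beta$ as above. The curve
$$c(t)=\Phi^{-t}\big(x^u(\phi_\varepsilon^tz)\big),\qquad t\in[t_1,t_2],$$
lies in $W^{uu}(z)$. It is therefore a uniform limit of curves $c_i\subset W^+$.

Move each point $c_i(t)$ by the flow, for time $t+o(1)$, until it reaches $\Pi$. This gives curves in $W^+\cap\Pi$ that converge uniformly to $t\mapsto x^u(\phi^t_\varepsilon z)$. For large $i$ their ends lie on opposite sides of $x^s(N)$. So each of them contains a point $x^s(w_i)$, and $w_i\in A$ by definition.

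Passing to a limit, we find $t\in(t_1,t_2)$ and $w\in C$ with $x^u(\phi_\varepsilon^tz)=x^s(w)$. This is (T). $\square$

### 3.2. Proof of Lemma 2.5

The set $C'=\overline{N\setminus C}$ is non-empty, invariant, and equal to the closure of its interior. It suffices to check the backward version of (T) for $w\notin C$.

Suppose that $\Delta\circ\sigma^{-1}$ has opposite signs at the ends of a segment of the orbit of $w$. By (2.1), the segment contains a zero $w^*$ at which the sign changes. By invariance, $w^*\notin C$. Put $z^*=\sigma^{-1}(w^*)$. Then $\Delta$ takes both signs in every neighborhood of $z^*$. We must show that $z^*\in C'$.

Assume instead that $z^*\in\operatorname{int}C$. By (2.1), there are arbitrarily small flow boxes $O\subset C$ around $z^*$ such that $\Delta$ does not vanish on the exit face of $O$. Then $\Delta$ has one sign on this face, and it has the opposite sign somewhere in $O$. So $O$ contains an orbit segment with opposite signs at its ends.

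By (T), $\sigma(O)$ meets $C$. Shrinking $O$ gives $w^*\in C$, a contradiction. $\square$

## 4. Density of forward sets: proof of Proposition 2.6

Let $C_j$ be forward sets along an approximating sequence. After passing to a subsequence, they converge to a non-empty compact set $C$, which is $\phi^t$-invariant. We have to show that $C=N$.

For backward sets, $X$ is replaced by $-X$ and the proof is the same.

### 4.1. Motion along the scattering field

By Lemma 2.1, for $t$ in any bounded interval,
$$\varepsilon_j^{-1}\big(\phi_j^{-t}\circ\sigma_j\circ\phi_j^t(z)-z\big)\ \longrightarrow\ D\phi^{-t}\,X(\phi^tz) \tag{4.1}$$
in $C^1$ with respect to $(t,z)$. The flow $\phi^t$ preserves the actions, so the action component of the limit is $\xi(\phi^tz)$.

**(1) Simple zeros.** Suppose that $\phi^{t_0}z_0$ is a simple zero of $\partial_\omega M$. For $z$ near $z_0$, the equation $\Delta_j(\phi_j^tz)=0$ has a unique solution $t=\tau_j(z)$ near $t_0$. The functions $\tau_j$ converge in $C^1$ to a function $\tau$. Put
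$$S_j(z)=\phi_j^{-t}\circ\sigma_j\circ\phi_j^{t}(z)\big|_{t=\tau_j(z)} .$$
By (T), $S_j$ maps points of $C_j$ into $C_j$.

By (4.1), $(S_j-\mathrm{id})/\varepsilon_j$ converges in $C^1$ to a smooth vector field $Y$ with action component $-\partial_\varphi M(\phi^{\tau(z)}z)$. Let $\psi^s$ be the local flow of $Y$. The convergence of Euler's scheme gives, for small $s\geq0$,
$$S_j^{\lfloor s/\varepsilon_j\rfloor}\to\psi^s\quad\text{in }C^1. \tag{4.2}$$
In particular, $C$ is locally forward invariant under $\psi^s$.

**(2) Crossings.** We call a zero $z$ of $\partial_\omega M$ a *crossing* if this function changes sign at $z$ along the orbit. A crossing need not be simple. By (C1), every local extremum of $M$ along an orbit is a crossing.

**Lemma 4.1.** *Let $z=(I,\varphi)\in C$ be a crossing, and let $\eta>0$. There is a continuous curve $(I(s),\varphi(s))\in C$, $s\in[0,s_0]$, starting at $z$, such that*
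$$|I(s)-I-s\,\xi(z)|\le\eta s.$$

*Proof.* Choose a small $t_0>0$ and a small closed ball $O$ around $z$ such that, for all $x\in O$,

- $\partial_\omega M$ has opposite signs at $\phi^{-t_0}x$ and $\phi^{t_0}x$, and
- $|\xi(\phi^tx)-\xi(z)|<\eta/2$ for $|t|\le t_0$.

For large $j$, property (T) assigns to each $x\in C_j\cap O$ a point $x'=\phi_j^{-t}\sigma_j\phi_j^t(x)\in C_j$ with $|t|<t_0$. By (4.1), $|x'-x|=O(\varepsilon_j)$, and the increment of the action is within $\eta\varepsilon_j$ of $\varepsilon_j\xi(z)$.

Start from points of $C_j$ that tend to $z$, and repeat this step $\lfloor s_0/\varepsilon_j\rfloor$ times. For small $s_0$ the chains stay in $O$. Their linear interpolations with time step $\varepsilon_j$ are uniformly Lipschitz. Any limit is the required curve. $\square$

### 4.2. The limit set is the whole of $N$

Let $K\subset\Sigma$ be the projection of $C$, and let $K_0=\{I:\{I\}\times\mathbb T^n\subset C\}$. Both sets are closed. By invariance, every non-resonant point of $K$ belongs to $K_0$.

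**(1) Non-periodic points of $K$ belong to $K_0$.** Let $z=(I,\varphi)\in C$ with $I$ non-periodic. By (C2), the orbit of $z$ contains $n-1$ simple zeros at which the vectors $\partial_\varphi M$ are linearly independent. They define local flows $\psi_1,\dots,\psi_{n-1}$ near $z$. For small $s_i\ge0$,
$$\psi_{n-1}^{s_{n-1}}\circ\dots\circ\psi_1^{s_1}(z)\in C .$$
The action of this point, as a function of $(s_1,\dots,s_{n-1})$, is a local diffeomorphism to $\Sigma$ at the origin. Hence $I$ lies in the closure of the interior of $K$. So $I$ is a limit of non-resonant points of $K$, and $I\in K_0$.

**(2) Periodic points of $K$ belong to $K_0$.** Let $(I,\varphi)\in C$ with $I$ periodic. By (C1), $M$ is not constant on the orbit of this point. Its maximum and minimum on the orbit give two distinct crossings, and by (C3) we have $\xi\neq0$ at one of them.

Apply Lemma 4.1 there with $\eta<|\xi|$. It shows that every neighborhood of $I$ contains uncountably many points of $K$. Some of them are non-periodic, so $I\in K_0$ by step (1).

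We have proved that $C=K\times\mathbb T^n$.

**(3) The set $K$ is the whole of $\Sigma$.** Suppose not. Since $\Sigma$ is connected, $K$ has a boundary point. In a chart around it, take a nearby point outside $K$, and let $I$ be a nearest point of $K$. Minus the squared distance to the outside point is a smooth function $g$ such that $g|_K$ has a local maximum at $I$ and
$$v:=\nabla g(I)\in\omega(I)^\perp\setminus\{0\}.$$

By (C4), $M(I,\cdot)$ has a strict local maximum at some $\varphi_0$. For small $\kappa>0$, the function $M(I,\varphi)+\kappa\langle v,\varphi-\varphi_0\rangle$ has a local maximum at some $\varphi_1$ near $\varphi_0$. The added term is constant in the direction $\omega(I)$. Hence $(I,\varphi_1)$ is a crossing, and $\xi=\kappa v$ there.

This crossing belongs to $C$. Lemma 4.1 with $\eta<\kappa|v|$ gives points of $K$ arbitrarily close to $I$ at which $g>g(I)$. This contradiction completes the proof. $\square$

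## 5. Existence of the blender: proof of Proposition 2.7

We first find a family of return maps that are almost affine in rescaled coordinates. We then show that this family has the covering property.

### 5.1. Return maps in rescaled coordinates

Let $\varphi^*$ be a maximum point of $M(I^*,\cdot)$. It is non-degenerate by (C5), so $z^*=(I^*,\varphi^*)$ is a simple zero of $\partial_\omega M$. Let $S_j$, $Y$ and $\psi^s$ be the corresponding objects of Section 4.1.

Put $e=\omega(I^*)/|\omega(I^*)|$. Parametrize $\Sigma$ near $I^*$ by the orthogonal projection $y\in e^\perp$ of $I-I^*$. Consider the local cross-section
$$\mathcal S=\{(I(y),\varphi^*+\theta):\ y,\theta\in e^\perp\text{ small}\}.$$
Any map that takes a part of $\mathcal S$ close to $z^*$ will be followed by the projection to $\mathcal S$ along the inner flow. For the unperturbed flow, this projection preserves $y$.

**(1) The scattering flow.** The flow $\psi^s$ induces on $\mathcal S$ a map
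$$(y,\theta)\mapsto\big(y+s\,b(y,\theta)+O(s^2),\ \theta+O(s)\big),$$
with remainders estimated in $C^1$. Here $b(0,\theta)=-\nabla\mathcal L(\theta)$, where
$$\mathcal L(\theta)=\max_{t\text{ near }0}M(I^*,\varphi^*+\theta+te).$$
The function $\mathcal L$ has a non-degenerate maximum at $0$. Thus $b(0,\theta)=Q\theta+O(|\theta|^2)$ with $Q$ invertible.

We rescale by
$$\theta=\delta\Theta,\qquad y=\delta sJ,$$
where $0<s\ll\delta\ll1$. On any fixed ball, the rescaled map is $O(\delta+s/\delta)$-close in $C^1$ to
$$\Psi(J,\Theta)=(J+Q\Theta,\ \Theta).$$

**(2) Passages along the torus.** Put
$$\nu(y)=\frac{\omega(I(y))}{\langle\omega(I(y)),e\rangle}-e\ \in\ e^\perp.$$
Then $\nu(0)=0$, and $\mathcal T=D\nu(0)$ is invertible by the choice of $I^*$. Write a vector $m\in2\pi\mathbb Z^n$ as $m=\ell e+m^\perp$ with $m^\perp\in e^\perp$. If $m^\perp$ is small, the return to $\mathcal S$ by $\phi^t$ with winding $m$ is
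$$(y,\theta)\mapsto(y,\ \theta+\ell\nu(y)-m^\perp).$$

The linear flow in the direction $e$ is minimal on $\mathbb T^n$. Hence there is $L(\delta)$ such that, for any $\kappa\in\mathbb R$, any bounded $c\in e^\perp$ and any $s>0$, some $m$ satisfies
$$|m^\perp+\delta c|<\delta^2,\qquad|\ell-\kappa/s|<L(\delta).$$
For fixed $\kappa$ and $c$, the rescaled return map is then $O(\delta+sL(\delta))$-close in $C^1$, on any fixed ball, to
$$F_{\kappa,c}(J,\Theta)=(J,\ \Theta+\kappa\mathcal TJ+c).$$
So the irrationality of the rotation lets us choose the translation $c$ freely, without changing the linear part.

**(3) Composition.** Put $B=F_{\kappa,0}\circ\Psi$. If $\lambda$ is an eigenvalue of $B$, a direct substitution shows that $(\lambda-1)^2/\lambda$ is an eigenvalue of $\kappa\mathcal TQ$. For $|\lambda|=1$ this number has modulus at most $4$. Since $\mathcal TQ$ is invertible, we can fix a large $\kappa$ for which $B$ is hyperbolic.

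For $x=(J,\Theta)$ we have
$$F_{\kappa,c'}\circ\Psi\circ F_{0,c}(x)=Bx+\big(Qc,\ c+c'+\kappa\mathcal TQc\big).$$
As $Q$ is invertible, the translation part here is an arbitrary vector.

**Lemma 5.1.** *Given a finite set $\mathcal G\subset e^\perp\times e^\perp$, a ball and $\eta>0$, there are $\delta,s>0$ with the following property. Along any approximating sequence and for all large $j$, there are maps $g_a$, $a\in\mathcal G$, defined on this ball in the rescaled coordinates, such that*

- *$g_a$ is $\eta$-close in $C^1$ to $x\mapsto Bx+a$, and*
- *$g_a$ maps points of any forward set into the same set.*

*Proof.* Choose first $\delta$ and then $s$ so small that the compositions of the maps from steps (1) and (2) are $\eta/2$-close to the required affine maps. Only finitely many flow times are involved, and they are now fixed.

Replace $\phi^t$ by $\phi_j^t$, and replace $\psi^s$ by $S_j^{\lfloor s/\varepsilon_j\rfloor}$. The resulting maps preserve forward sets. By (4.2), they converge in $C^1$ to the previous compositions. $\square$

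### 5.2. Covering property

Let $E^+\oplus E^-$ be the splitting into the expanding and contracting subspaces of $B$. Take norms in which $B^{-1}|_{E^+}$ and $B|_{E^-}$ are contractions by a factor $\lambda_0<1$, and use their maximum. Let $\mathbb B$ be the closed unit ball.

Choose a finite grid $\mathcal G$ so large and so fine that, for each $x\in\mathbb B$, there are $a,a'\in\mathcal G$ with
$$|Bx+a|<\tfrac1{20},\qquad|B^{-1}(x-a')|<\tfrac1{20}.$$
Apply Lemma 5.1 with a sufficiently large ball and a sufficiently small $\eta$. The maps $g_a$ and $g_a^{-1}$ are then defined on $2\mathbb B$, and they have the *covering property*:
$$\text{for each }x\in\mathbb B\text{ there are }a,a'\in\mathcal G\text{ with }\ |g_a(x)|<\tfrac1{10},\quad|g_{a'}^{-1}(x)|<\tfrac1{10}. \tag{5.1}$$

An *unstable disc* of radius $r\le1$ with center $(x^+,x^-)\in\mathbb B$ is the graph of a $\frac12$-Lipschitz function, from the closed $r$-ball around $x^+$ in $E^+$ to $E^-$, that passes through the center. *Stable discs* are defined symmetrically.

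For small $\eta$,
$$\mu:=\lambda_0^{-1}-\eta>1,\qquad (\lambda_0/2+\eta)/\mu\le\tfrac12 .$$
Therefore the image under $g_a$ of an unstable disc of radius $r$ contains an unstable disc of radius $\min(1,\mu r)$ around the image of the center, whenever that image lies in $\mathbb B$. The same holds for stable discs and $g_a^{-1}$, with a possibly different $\mu>1$.

**Lemma 5.2.** *For any open sets $O_1,O_2$ meeting $\mathbb B$, some composition of the maps $g_a$ takes a point of $O_1$ into $O_2$, with all intermediate points in $2\mathbb B$.*

*Proof.* Take a small unstable disc in $O_1$ with center in $\mathbb B$. Iterate it, choosing at each step a map from (5.1) that sends the center into $\frac1{10}\mathbb B$. After finitely many steps we obtain an unstable disc of radius $1$ with center in $\frac1{10}\mathbb B$. In the same way, backward iterations of a small stable disc in $O_2$ give a stable disc of radius $1$ with center in $\frac1{10}\mathbb B$.

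These two discs are graphs of $\frac12$-Lipschitz functions that are defined on the balls of radius $\frac9{10}$ around zero and are bounded by $\frac6{10}$. By the contraction principle, they intersect. The intersection point gives the required orbit. $\square$

### 5.3. End of the proof

Let $U$ be a short open $\phi^t$-flow box over the interior of $\frac12\mathbb B\subset\mathcal S$. It does not depend on $j$. For large $j$, the $\phi_j^t$-orbit of every point of $U$ meets $\mathbb B$.

Let $C$ be a forward set that meets $U$. Then its interior meets $U$, and hence, by invariance, meets $\mathbb B$. By Lemmas 5.1 and 5.2, $C$ meets every open subset of $\mathcal S$ that meets $\mathbb B$. Since $C$ is closed, it contains $\mathbb B$. By invariance, it contains $U$. $\square$

## Appendix

### A1. First-order formulas: proof of Lemma 2.1

For $t<0$, let $(\alpha(t),\beta(t))$ be the difference between the $(I,\varphi)$-components of the orbit of $x^u(z)$ and of the orbit of $z\in\Lambda_\varepsilon$. For $t>0$, define it in the same way using $x^s(z)$. These differences decay exponentially as $|t|\to\infty$, uniformly in $\varepsilon$. Hence
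$$x^u(z)-x^s(z)=\int_{\mathbb R\setminus\{0\}}(\dot\alpha,\dot\beta)\,dt.$$

Hamilton's equations give
$$\dot\alpha=-\varepsilon[\partial_\varphi H_1],\qquad\dot\beta=D^2h\,\alpha+O(|\alpha|^2)+\varepsilon[\partial_IH_1],$$
where the brackets denote the difference of the values on the two orbits. Divide by $\varepsilon$, pass to the limit by dominated convergence, and use $\int\alpha\,dt=-\int t\dot\alpha\,dt$. This yields
$$\lim_{\varepsilon\to0}\varepsilon^{-1}(x^u-x^s)=(-\partial_\varphi M,\ \partial_IM).$$

Both $x^u$ and $x^s$ are smooth in $(z,\varepsilon)$ and equal the inclusion at $\varepsilon=0$. So the remainder is $O(\varepsilon^2)$ in $C^{2n+2}$, and the formula for $\sigma_\varepsilon$ follows. Finally, $h\circ x^s=E+O(\varepsilon)$ with derivatives, so
$$\varepsilon\Delta_\varepsilon=h\circ x^s-h\circ x^u+O(\varepsilon^2)=\varepsilon\,\partial_\omega M+O(\varepsilon^2).\qquad\square$$

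### A2. Genericity: proof of Lemma 2.2

**(1) The range of the Melnikov map.** The map $H_1\mapsto M$ is linear and continuous from $\mathcal B$ to every $C^r(N)$. We claim that, for each fixed $I$, every real trigonometric polynomial occurs as $M(I,\cdot)$.

Fix $k\in\mathbb Z^n$. Since $q_0$ is injective, it pushes $(1-\cos q_0(t))\,e^{it\langle k,\omega(I)\rangle}dt$ forward to a non-zero finite measure on $\mathbb T$. So there is a real trigonometric polynomial $g$ with $g(0)=0$ and
$$\hat g:=\int g(q_0(t))\,e^{it\langle k,\omega(I)\rangle}dt\ne0.$$
The perturbation $g(q)\operatorname{Re}(ce^{i\langle k,\varphi\rangle})$, $c\in\mathbb C$, has $M(I,\cdot)=\operatorname{Re}(c\,\hat g\,e^{i\langle k,\varphi\rangle})$. This proves the claim.

In particular, the finite jets of $M(I,\cdot)$ at finitely many distinct points can be prescribed arbitrarily.

**(2) A transversality principle.** Let $P$ be a second countable manifold with $\dim P<d$. Let $G:\mathcal B\times P\to\mathbb R^d$ be continuous, linear in the first argument and $C^1$ in the second. Assume that each $G(\cdot,x)$ is onto. Then $G(H_1,\cdot)$ has no zeros for a residual set of $H_1$.

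To see this, cover $P$ by countably many compact sets $P'$, on each of which $G(\cdot,x)$ is invertible on a fixed $d$-dimensional subspace $L\subset\mathcal B$. The set of $H_1$ having a zero in $P'$ is closed. Its intersection with any translate of $L$ is a $C^1$ image of $P'$, so it has measure zero. Hence this set is nowhere dense.

**(3) The five conditions.** In each case below, surjectivity follows from step (1).

- For (C1), there are $2n$ equations on $N$, and $\dim N=2n-1$.
- For (C3), fix one of the countably many periodic $I$. The unknowns $(\varphi,t)$, with $\varphi+t\omega\neq\varphi$ in $\mathbb T^n$, have dimension $n+1$. The vanishing of $\partial_\varphi M$ at both points gives $2n>n+1$ equations.
- For (C4), the unknowns are $I$ and $n+1$ distinct points of $\mathbb T^n$, of total dimension $n-1+n(n+1)$. Criticality and equality of the values give $n(n+1)+n$ equations.
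- For (C5), the unknowns are $\varphi$ and a unit vector $w$, of total dimension $2n-1$. The conditions $\partial_\varphi M=0$ and $\partial^2_\varphi M\,w=0$ at $I^*$ give $2n$ equations.

For (C2), put $l=3n-2$. The unknowns are a point $z\in N$, a unit vector $v\perp\omega(I)$, and times $t_1,\dots,t_l$ for which the points $\phi^{t_i}z$ are distinct. Their total dimension is $3n-3+l<2l$. At each of the $l$ points impose $\partial_\omega M=0$, together with one of the two equations
$$\partial^2_\omega M=0\qquad\text{or}\qquad\langle v,\partial_\varphi M\rangle=0.$$
For a residual set of $H_1$, none of these $2^l$ systems has a solution.

A non-periodic orbit contains infinitely many zeros of $\partial_\omega M$. Otherwise $M$ would be eventually strictly monotone along a recurrent orbit, which is impossible. Hence, for each $v$, one of these zeros is simple and has $\langle v,\partial_\varphi M\rangle\ne0$. This is (C2). $\square$
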